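\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\tK}{\widetilde K}
\newcommand{\hg}{\widehat\gamma}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[One island in the parabolic Anderson model]
{A necessary and sufficient condition for the parabolic Anderson model to localize on a single island}
\author{Claude}
\date{Autonomous unpublished manuscript}

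\begin{abstract}
We consider the parabolic Anderson model $\partial_tu=\frac12\Delta u+u\dot W$ on $\RR^d$, started from a point mass, with a Gaussian noise that is white in time and homogeneous in space. In every dimension we prove that the normalized solution concentrates on a single ball of bounded radius, uniformly in time, if and only if the quenched Lyapunov exponent is negative. Under the same condition the associated directed polymer is, at each time, within a tight distance of one path determined by the noise. This proves the favorite region conjecture for these models. The result applies to every fractional noise that is white in time and for which the equation is solvable, including those that are rough in space.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the shape of the solution to the parabolic Anderson model (PAM) on $\RR^d$, $d\ge1$, started from a point mass:
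\begin{equation}\label{PAM}
\left\{\begin{aligned}
&\partial_t u(t,x)=\tfrac12\Delta u(t,x)+u(t,x)\dot W(t,x),\qquad t>0,\ x\in\RR^d,\\
&u(0,\cdot)=\delta_0 .
\end{aligned}\right.
\end{equation}
The product is taken in the It\^o--Skorohod sense. The noise is centered and Gaussian, and in the sense of distributions
\[
\EE[\dot W(t,x)\dot W(s,y)]=\delta(t-s)\gamma(x-y),\qquad
\gamma(x)=\int_{\RR^d}e^{i\xi\cdot x}\,\hg(\xi)\,d\xi .
\]
We make two assumptions throughout.
\begin{enumerate}
\item[(A1)] The function $\hg$ is even, nonnegative and locally integrable, and it is positive almost everywhere near the origin.
\item[(A2)] The equation with noise $\sqrt2\,\dot W$ and initial value $1$ has a square integrable solution. That is, its Wiener chaos expansion converges in $L^2(\Omega)$.
\end{enumerate}
The covariance $\gamma$ need not be nonnegative. When it is, (A2) follows from Dalang's condition $\int(1+|\xi|^2)^{-1}\hg(\xi)d\xi<\infty$ \cite{Dal}.

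Our main example is the fractional noise with temporal Hurst parameter $H_0=1/2$ and spatial parameters $H_j\in(0,1)$:
\begin{equation}\label{frac}
\hg(\xi)=c\prod_{j=1}^d|\xi_j|^{1-2H_j},\qquad c>0 .
\end{equation}
Liu, Hu and Wang \cite[Proposition 1.6]{LHW}, following Chen and Hu \cite{CH}, show that in this case (A2) holds if and only if
\begin{equation}\label{range}
H_1+\dots+H_d>d-1\qquad\text{and}\qquad \sum_{j=1}^d\Big(\frac34-H_j\Big)_+<\frac12 .
\end{equation}

Once the solution exists, one wants to know what it looks like. The model is studied mainly as the basic example of intermittency \cite{CM}: the mass of $u(t,\cdot)$ should sit on a few small islands. Moments do not decide how many islands there are, because they are dominated by atypical realizations of the noise. Put
\[
Z_t=\int_{\RR^d}u(t,x)\,dx,\qquad \rho_t(x)=\frac{u(t,x)}{Z_t},\qquad
\lambda=\lim_{t\to\infty}\frac1t\,\EE\log Z_t .
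\]
The quenched Lyapunov exponent $\lambda$ exists and is finite, and $\lambda\le0$ since $\EE Z_t=1$. The density $\rho_t$ is the law of the endpoint $b_t$ under the directed polymer measure $\mu_t$. This is the random probability measure on paths $b:[0,t]\to\RR^d$ given by the Feynman--Kac formula; see Section~\ref{s.pre}. We ask two questions.
\begin{enumerate}
\item[(Q1)] Under what necessary and sufficient condition does a single island of bounded size carry almost all of $\rho_t$?
\item[(Q2)] When it does, has this mass travelled along a single path?
\end{enumerate}

\subsection{Main results}

For $0\le s\le t$, let $x_t(s)\in\RR^d$ be the point whose coordinates are the smallest medians of the coordinates of $b_s$ under $\mu_t$. It is a function of the noise. The following theorem answers both questions.

\begin{theorem}\label{t.main}
Let $d\ge1$ and assume {\rm(A1)} and {\rm(A2)}.
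\begin{enumerate}
\item[(i)] If $\lambda<0$, then
\begin{equation}\label{path}
\lim_{\ell\to\infty}\ \sup_{0\le s\le t<\infty}\EE\,\mu_t\big(|b_s-x_t(s)|>\ell\big)=0 .
\end{equation}
In particular,
\begin{equation}\label{island}
\lim_{\ell\to\infty}\ \sup_{t>0}\ \EE\int_{|x-x_t(t)|>\ell}\rho_t(x)\,dx=0 .
\end{equation}
\item[(ii)] If $\lambda=0$, then for every $\ell>0$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\EE\Big[\sup_{y\in\RR^d}\int_{|x-y|\le\ell}\rho_t(x)\,dx\Big]dt=0 .
\]
\end{enumerate}
Thus $\lambda<0$ is necessary and sufficient for each of \eqref{path} and \eqref{island}.
\end{theorem}

Part (ii) follows from a classical argument. The new statement is part (i). It holds at all times, without averaging in $s$ or $t$, and it does not require the noise to be strong.

\begin{corollary}\label{c.frac}
For the fractional noise \eqref{frac}, both \eqref{path} and \eqref{island} hold for every $c>0$ and in the whole range \eqref{range} where the equation is solvable. They also hold for the Riesz kernels $\gamma(x)=c|x|^{-\alpha}$ with $0<\alpha<\min(2,d)$.
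\end{corollary}

\begin{example}
Let $\gamma=\beta^2\gamma_*$, where $\gamma_*\not\equiv0$ is a smooth, nonnegative and compactly supported covariance function. In every dimension $\lambda<0$ for large $\beta$ (Lemma~\ref{l.large}), and then there is one island. If $d\ge3$ and $\beta$ is small, $Z_t$ is bounded in $L^2$ and $\lambda=0$. So both alternatives occur. Theorem~\ref{t.main} shows that no value of $\beta$ produces a phase in which several distant islands share the mass.
\end{example}

Two further results are obtained on the way. The first says that moments of arbitrarily small order grow faster than the typical value.

\begin{proposition}\label{p.moments}
If $\lambda<0$, then $\lim_{t\to\infty}t^{-1}\log\EE Z_t^m>m\lambda$ for every $m\in(0,1]$.
\end{proposition}

The second says that the masses of the unit cubes, arranged in decreasing order, decay faster than any power. Let $Q_x=x+[0,1)^d$ for $x\in\ZZ^d$. For a probability vector $\nu$ on $\ZZ^d$, let $\cT_N(\nu)$ be the mass that remains after its $N$ largest entries are removed. Define
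\[
\pi_t(N,A)=\sup_{1\le s\le t}\PP\Big(\cT_N\big((\mu_t(b_s\in Q_x))_{x\in\ZZ^d}\big)>N^{-A}\Big).
\]

\begin{proposition}\label{p.cubes}
If $\lambda<0$, then $\lim_{N\to\infty}\limsup_{t\to\infty}\pi_t(N,A)=0$ for every $A>0$.
\end{proposition}

The proof of Theorem~\ref{t.main}(i) has three steps. First, we show that there are local configurations of the noise, called boosts, which multiply the mass by a large factor $y$ and have probability at least $y^{-m}$, with $m$ as small as we please. Second, if the mass were spread over many cubes, some of them would receive a boost and $Z_t$ would grow faster than $e^{\lambda t}$. This gives Proposition~\ref{p.cubes}. Third, we resample a small fraction of the noise over a long time interval. Distant islands are then multiplied by independent lognormal factors of large variance. As there are few competitors, one of them wins by a wide margin. A Gaussian integration by parts makes this precise.

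\subsection{Comparison with existing results}

For time independent potentials on the lattice, concentration on one island is proved by spectral methods; see Biskup, K\"onig and dos Santos \cite{BKS} and the references there. These methods do not apply to a noise that is white in time.

For directed polymers, localization around one path is part of the picture of Fisher and Huse \cite{FH}. Carmona and Hu \cite{CaH} and Comets, Shiga and Yoshida \cite{CSY} related $\lambda$ to the overlap of two independent paths. This shows that, when $\lambda<0$, some site carries a positive fraction of the endpoint mass on average over time. The continuous model with smooth noise was introduced by Rovira and Tindel \cite{RT}. The sign of $\lambda$ for slowly decaying covariances was studied by Lacoin \cite{Lac} and, in a critical case, by Berger and Cottini \cite{BeC}.

Bates and Chatterjee \cite{BC} proved on $\ZZ^d$ that, when $\lambda<0$, the endpoint distribution is asymptotically purely atomic. Their limit objects allow countably many islands infinitely far apart. They obtained concentration on one island along a set of times of positive density, and left open whether the limit objects have only one island. Versions in continuous space are due to Br\"oker and Mukherjee \cite{BM} and to Bakhtin and Seo \cite{BS}. For paths, Chatterjee \cite{Cha} and Bates \cite{Bat} proved localization in the sense of a positive overlap with distinguished paths.

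The assertion that a single region of bounded size suffices is known as the favorite region conjecture. As far as we know, it has been proved only for exactly solvable models with $d=1$. Comets and Nguyen \cite{CN} treated the stationary log-gamma polymer, and Das and Zhu \cite{DZ} treated \eqref{PAM} with space-time white noise. Both papers also identify the limiting shape of the island. Theorem~\ref{t.main} proves the conjecture for \eqref{PAM} in all dimensions and throughout the phase $\lambda<0$.

The analogous statement on a tree is false. There the mass is shared by many branches with Poisson--Dirichlet weights \cite{DS,BRV}, and Proposition~\ref{p.moments} fails as well. Our proof distinguishes $\RR^d$ from a tree through its polynomial volume growth, in Section~\ref{s.moments}.

Several ideas come from earlier work. Bounding $\lambda$ by fractional moments is the method of Comets and Vargas \cite{CV}, and Lemma~\ref{l.rate} is a weaker continuous analogue of a result of Alexander and Zygouras \cite{AZ}. The gain from choosing the time of a rare event is reminiscent of Junk's bound $1+2/d$ for the integrability exponent in weak disorder \cite{Jun}. The perturbation in Section~\ref{s.proof} is the one used for stochastic stability in spin glasses \cite{AC}, and the heuristic behind it is that of Ruzmaikina and Aizenman \cite{RA}. The choice of scale in Proposition~\ref{p.pure} is a version of the pinning lemma \cite{Mon}.

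We obtain no rate in \eqref{path}, and we do not prove that the shape of the island converges in law. Lattice models and noises with $H_0\ne1/2$ are not treated.

\subsection{Structure of the paper}

Section~\ref{s.pre} constructs the polymer measure and collects basic estimates. Propositions~\ref{p.moments} and \ref{p.cubes} are proved in Sections~\ref{s.moments} and \ref{s.cubes}. Section~\ref{s.proof} contains the proofs of Theorem~\ref{t.main} and Corollary~\ref{c.frac}. Four auxiliary lemmas are in the appendix.

\section{Preliminaries}\label{s.pre}

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and $\hg$. The heat kernel is $G_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$.

For an integer $R\ge1$, let $W^R$ be the part of the noise with spatial frequencies $|\xi|\le R$. Its spatial covariance $\gamma_R(x)=\int_{|\xi|\le R}e^{i\xi\cdot x}\hg(\xi)d\xi$ is smooth and bounded. For a time interval $I$ and a continuous path $b$, put
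\[
H^R_I(b)=\int_IW^R(ds,b_s),\qquad \mathcal E^R_I(b)=\exp\Big(H_I^R(b)-\tfrac12|I|\gamma_R(0)\Big).
\]
The Gaussian process $H_I^R$ has covariance $\int_I\gamma_R(b_s-b'_s)ds$. We use jointly measurable versions throughout. The noise has three standard properties.
\begin{enumerate}
\item[(P1)] It is independent on nonoverlapping time intervals. Its law is invariant under translations of time and space and under $x\mapsto-x$.
\item[(P2)] For a deterministic continuous path $\psi$, the family $H^R_I(\cdot+\psi)$ has the same law as the family $H^R_I(\cdot)$.
\item[(P3)] If $\tau_x$ denotes translation in space, then $\PP(a\cap\tau_xa)\to\PP(a)^2$ as $|x|\to\infty$, for every event $a$. This holds because the spectral measure is absolutely continuous.
\end{enumerate}

Let $w_I^R(x,y)$ be the average of $\mathcal E_I^R$ over the Brownian bridge from $x$ to $y$ on $I$. It is a martingale in $R$, bounded in $L^2$ by Lemma~\ref{l.unit}. Denote its limit by $w_I(x,y)$, and set
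\[
U_I(x,y)=G_{|I|}(x-y)\,w_I(x,y).
\]
By (P1) and (P2), the law of $w_I(x,y)$ depends only on $|I|$. The Chapman--Kolmogorov identity passes to the limit. So does the Feynman--Kac formula, which identifies $u(t,\cdot)=U_{[0,t]}(0,\cdot)$ with the chaos solution of \eqref{PAM}.

Let $P_0$ be Wiener measure. The random measures $\mathcal E^R_{[0,t]}(b)P_0(db)$ converge to a Gaussian multiplicative chaos of total mass $Z_t$, in the sense that the integral of each fixed $P_0$-integrable function converges in $L^1(\Omega)$; see \cite{Kah,Sha}. Its normalization is $\mu_t$. For $0=s_0<s_1<\dots<s_k=t$, the density of $(b_{s_1},\dots,b_{s_k})$ under $\mu_t$ is
\begin{equation}\label{fdd}
Z_t^{-1}\prod_{i=1}^kU_{[s_{i-1},s_i]}(z_{i-1},z_i),\qquad z_0=0 .
\end{equation}
Hence $b$ is a Markov process under $\mu_t$. We write $\langle\cdot\rangle$ for the average over independent paths $b,b'$ with law $\mu_t$.

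Let $I_1,\dots,I_k$ be nonoverlapping intervals, and let $\nu$ be a finite nonzero measure on $(\RR^d\times\RR^d)^k$. We call
\[
Y=\int\prod_{j=1}^kw_{I_j}(x_j,y_j)\,\nu(dx\,dy)
\]
a \emph{partition function}. By Chapman--Kolmogorov, its intervals can be subdivided at will. To \emph{switch off} an interval means to replace its factor $w$ by $1$.

\begin{lemma}\label{l.basic}
There is $\theta_0\in(0,1)$ such that every partition function $Y$ has the following properties.
\begin{enumerate}
\item[(a)] Let $Y^\circ$ be obtained by switching off $k$ intervals of length at most $1$, and let $\cG$ be generated by the noise outside them. Then $\EE[Y|\cG]=Y^\circ$ and
\[
\log Y^\circ-Ck\le\EE[\log Y|\cG]\le\log Y^\circ .
\]
\item[(b)] If the intervals of $Y$ have lengths at least $1$ and total length $t$, then
\[
\EE e^{\theta(\log Y-\EE\log Y)}\le e^{C\theta^2t},\qquad|\theta|\le\theta_0 .
\]
\end{enumerate}
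\end{lemma}

\begin{proof}
Switch off one interval $I$ with $|I|\le1$. Given the noise outside $I$, we have $Y/Y^\circ=\int w_I\,d\nu'$ for a probability measure $\nu'$. By Lemma~\ref{l.unit} this ratio has mean one, and its logarithm has uniformly bounded exponential moments of a fixed small order. This proves (a) for $k=1$, and the general case follows by iteration.

For (b), subdivide into at most $2t$ intervals of length at most $1$. Let $\EE_i$ denote expectation over the noise in the $i$th one. By the preceding paragraph,
$\EE_ie^{\theta(\log Y-\EE_i\log Y)}\le e^{C\theta^2}$ for small $|\theta|$.
The $i$th increment of the Doob martingale of $\log Y$ is the average of $\log Y-\EE_i\log Y$ over the later intervals. By Jensen's inequality it satisfies the same bound conditionally on the past. Multiplying these bounds proves (b).
\end{proof}

The next lemma uses (P2). Its first part goes back to \cite{SVBO}.

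\begin{lemma}\label{l.shear}
{\rm(a)} For $0\le s\le s'\le t$,
\[
\EE\big\langle|(b_{s'}-b_s)-(b'_{s'}-b'_s)|^2\big\rangle\le2d(s'-s).
\]
{\rm(b)} If $t=kh$ with $k$ a positive integer and $h\ge1$, then
$\sum_{i=1}^k\EE\langle|b_{ih}-b_{(i-1)h}|^2\rangle\le Ckh^{3/2}$.
\end{lemma}

\begin{proof}
Let $\psi$ be piecewise linear with $\psi(0)=0$. By the Cameron--Martin formula and (P2),
\begin{equation}\label{CM}
\big\langle e^{\int\psi'\cdot db}\big\rangle=e^{\|\psi'\|_2^2/2}\,Z_t^\psi/Z_t,
\end{equation}
where $Z_t^\psi$ has the law of $Z_t$.

Let $V$ be one coordinate of the vector in (a). Applying \eqref{CM} to $\pm\psi$ gives $\EE\log\langle e^{zV}\rangle=z^2(s'-s)$ for $z\in\RR$. Since $V$ is symmetric, $\langle e^{zV}\rangle\ge1+z^2\langle V^2\rangle/2$. Divide by $z^2$, let $z\to0$ and use Fatou's lemma. This proves (a).

For (b), let $V\in\RR^{kd}$ be the vector of increments divided by $\sqrt h$, and let $0<\theta\le\theta_0/2$. Jensen's inequality, \eqref{CM} and Lemma~\ref{l.basic}(b) give
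\[
\EE\langle e^{\theta z\cdot V}\rangle\le\EE\big[\langle e^{z\cdot V}\rangle^\theta\big]\le e^{\theta|z|^2/2+C\theta^2t},\qquad z\in\RR^{kd}.
\]
Average over a centered Gaussian $z$ with independent coordinates of variance $1/(2\theta)$. We get $\EE\langle e^{\theta|V|^2/4}\rangle\le2^{kd/2}e^{C\theta^2t}$. Hence $\EE\langle|V|^2\rangle\le C(k/\theta+\theta t)$. Take $\theta=\theta_0h^{-1/2}/2$.
\end{proof}

We now pass to unit cubes. For $x,y\in\ZZ^d$ let
\[
K_I(x,y)=\int_{Q_x}\int_{Q_y}U_I(x',y')\,dy'dx',\qquad \tK_I=e^{-\lambda|I|}K_I .
\]
We abbreviate $K_n=K_{[0,n]}$ and $\tK_n=\tK_{[0,n]}$ for real $n>0$. Put
\[
f(t)=\EE\log Z_t,\qquad f_0(t)=\EE\log w_{[0,t]}(0,0).
\]
Both are finite by Lemma~\ref{l.basic}(a). By Jensen's inequality $f$ is superadditive, so $\lambda=\lim f(t)/t=\sup f(t)/t$.

\begin{lemma}\label{l.glue}
Let $m\in(0,1]$. Let $I_1,\dots,I_k$ be successive intervals separated by gaps of length $1$, and let $\cG$ be generated by the noise in $\bigcup_jI_j$.
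\begin{enumerate}
\item[(a)] Let $I$ be the smallest interval containing all $I_j$. There is a constant $c_0\in(0,1)$ such that, for all $x_0,\dots,x_k\in\ZZ^d$,
\[
\EE\big[\tK_I(x_0,x_k)^m\big|\cG\big]\ge\Big(c_0^{k-1}\prod_{j=1}^k\tK_{I_j}(x_{j-1},x_j)\Big)^m .
\]
\item[(b)] Suppose that $I_1=[1,n+1]$ and that all $I_j$ have length $n\ge1$. Then, with $y_0=0$ and $g(x)=C_de^{-|x|^2/4}$,
\begin{equation}\label{chain}
\EE[Z_{k(n+1)}|\cG]\le\Sigma:=\sum_{x_1,y_1,\dots,x_k,y_k}\ \prod_{j=1}^kg(x_j-y_{j-1})K_{I_j}(x_j,y_j).
\end{equation}
Consequently,
\begin{equation}\label{CVbound}
e^{m\lambda(n+1)}\le C_d'\,m^{-d/2}\sum_y\EE K_n(0,y)^m .
\end{equation}
The constants $C_d$ and $C_d'$ depend only on $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Switching off a gap replaces its propagator by $G_1$. This kernel is bounded below on $Q_x\times Q_x$ and is at most $g(x-y)$ on $Q_x\times Q_y$. The upper bound gives \eqref{chain}. The lower bound and Lemma~\ref{l.basic}(a) give
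\[
\EE[\log K_I(x_0,x_k)|\cG]\ge\sum_j\log K_{I_j}(x_{j-1},x_j)-C(k-1).
\]
Part (a) follows from Jensen's inequality and $\lambda\le0$.

Finally, $e^{mf(k(n+1))}\le\EE\Sigma^m$. Since $z\mapsto z^m$ is subadditive,
$\EE\Sigma^m\le(\sum_xg(x)^m\sum_y\EE K_n(0,y)^m)^k$.
Taking $k$th roots and letting $k\to\infty$ proves \eqref{CVbound}.
\end{proof}

\begin{lemma}\label{l.rate}
For $t\ge3$, we have $\lambda t-C\sqrt t\log t\le f_0(t)\le f(t)\le\lambda t$.
\end{lemma}

\begin{proof}
By Jensen's inequality, every probability measure $\nu$ satisfies
\begin{equation}\label{jensen}
\EE\log\int w_{[0,t]}\,d\nu\ge f_0(t).
\end{equation}
In particular $f_0\le f$. Let $n=t-2$. Switching off the first and last units of time in $U_{[0,t]}(0,y)$ gives
\[
\EE\log K_n(0,y)\le\EE\log U_{[0,t]}(0,y)+C\le f_0(t)-|y|^2/(2t)+C .
\]
Take $m=\theta_0t^{-1/2}$. Lemma~\ref{l.basic}(b) gives $\sum_y\EE K_n(0,y)^m\le C(t/m)^{d/2}e^{mf_0(t)}$. Insert this in \eqref{CVbound} and take logarithms.
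\end{proof}

\section{Fractional moments}\label{s.moments}

In this section and the next we assume $\lambda<0$. Call $m\in(0,1]$ \emph{admissible} if
\[
\limsup_{r\to\infty}\frac1r\log\EE\tK_r(0,0)^m>0 .
\]
The value $m=1$ is admissible, since $\EE K_r(0,0)\ge cr^{-d/2}$ for $r\ge1$. We shall prove that every $m$ is admissible.

\begin{lemma}\label{l.boost}
Let $m$ be admissible and $L\ge1$. There are $r\ge1$ and an event $a$, determined by the noise in $[0,r]$, such that $p_0:=\PP(a)\in(0,\frac12]$ and $\tK_r(0,0)\ge Lp_0^{-1/m}$ on $a$.
\end{lemma}

\begin{proof}
Suppose that $y^m\PP(\tK_r(0,0)\ge y)$ is bounded over $r\ge1$ and $y>0$. By Lemma~\ref{l.unit}, $\EE\tK_r(0,0)^2\le e^{Cr}$. Splitting the range of $\tK_r(0,0)$ at $1$ and at $e^{Cr}$ gives $\EE\tK_r(0,0)^m=O(r)$, contrary to admissibility. So there are $r$ and $y$ with $y^m\PP(\tK_r(0,0)\ge y)\ge2L^m$. Let $a$ be a subevent of $\{\tK_r(0,0)\ge y\}$ with half its probability.
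\end{proof}

Given $(r,a,p_0)$ and an integer $k\ge1$, put
\[
h_k=k(r+1)+1,\qquad D_i=[(i-1)(r+1)+1,\ i(r+1)],\quad1\le i\le k .
\]
The rest of $[0,h_k]$ consists of $k+1$ gaps of length $1$. The \emph{boost} $A_x$ is the event that, for each $i$, the translate of $a$ to the interval $D_i$ and the site $x$ occurs. By independence,
\begin{equation}\label{boost}
\begin{gathered}
\PP(A_x)=p_0^k,\qquad\PP(A_x\cap A_y)=\PP(a\cap\tau_{y-x}a)^k,\\
\prod_{i=1}^k\tK_{D_i}(x,x)\ge L^kp_0^{-k/m}\quad\text{on }A_x .
\end{gathered}
\end{equation}

The next lemma shows that \eqref{CVbound} survives the removal of any event of polynomially small probability.

\begin{lemma}\label{l.trunc}
For each $m\in(0,1]$ there is $c_m>0$ such that the following holds for all large $n$. If $E$ is determined by the noise in $[0,n]$ and $\PP(E)\le n^{-4d-3}$, then
\[
\sum_{|y|\le n^2}\EE\big[\tK_n(0,y)^m;E^c\big]\ge c_m .
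\]
\end{lemma}

\begin{proof}
Use \eqref{chain} with $k=\lceil n^2\rceil$ and $t=k(n+1)$. Let $E_{j,x}$ be the translate of $E$ to the interval $I_j$ and the site $x$. Let $\Sigma^\circ$ be the sum $\Sigma$ with each $K_{I_j}(x_j,y_j)$ multiplied by $\1_{E^c_{j,x_j}}$. Let $\Sigma'$ be the part of $\Sigma$ in which $|x_j|>n^4$ for some $j$.

With probability $1-O(1/n)$, no $E_{j,x}$ with $j\le k$ and $|x|\le n^4$ occurs. In that case $\Sigma\le\Sigma^\circ+\Sigma'$. Since $\EE K_n(0,y)\le Ce^{-|y|^2/4n}$,
\[
\EE\Sigma'\le e^{-n^4}\Big(\sum_xg(x)e^{|x|}\sum_y\EE K_n(0,y)e^{|y|}\Big)^k\le e^{-n^4+Cn^3}.
\]
Next, $\sqrt t\log t=o(k)$. Lemmas~\ref{l.basic}(b) and \ref{l.rate} therefore give $Z_t\ge8e^{\lambda t-k}$ with probability tending to one. Also $\PP(Z_t>4\Sigma)\le1/4$ by \eqref{chain}. Hence $\PP(\Sigma^\circ\ge e^{\lambda t-k})\ge1/2$ for large $n$, and
\[
\tfrac12e^{m(\lambda t-k)}\le\EE(\Sigma^\circ)^m\le\Big(\sum_xg(x)^m\sum_y\EE[K_n(0,y)^m;E^c]\Big)^k .
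\]
Taking $k$th roots proves the bound for the sum over all $y$. The terms with $|y|>n^2$ contribute $o(1)$, because $\EE\tK_n(0,y)^m\le(Ce^{|\lambda|n-|y|^2/4n})^m$.
\end{proof}

We now improve the exponent. A boost can be placed at any of about $n/\log n$ times, and this choice gains a factor of that order. To keep the different choices disjoint, it is enough that the boost be polynomially rare.

\begin{lemma}\label{l.improve}
If $m'$ is admissible, then so is $m=\big(1-\frac1{12d+10}\big)m'$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l.boost} to $m'$ and $L=1/c_0$. By (P3), fix an integer $\ell_0$ with $\PP(a\cap\tau_xa)\le p_0^{3/2}$ for $|x|\ge\ell_0$. Let $k$ be large, put $p=p_0^k$, and define $n$ by $p=n^{-(6d+5)}$. Then
\[
h:=h_k=O(\log n),\qquad p^{1-m/m'}=n^{-1/2}.
\]
In Step 1 the constants may depend on $m$, $r$ and $a$, but not on $k$.

\smallskip\noindent\textbf{Step 1: One boost.}
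Let $\mathcal J=\{j\in\ZZ:n\le jh\le2n\}$ and $B=\{x\in\ZZ^d:|x|\le4n^2\}$. Let $A_{j,x}$ and $D_{j,i}$ be the translates of $A_x$ and $D_i$ by the time $jh$. For $j\in\mathcal J$ put
\[
E_j=\bigcup_{j'\in\mathcal J,\ j'<j}\ \bigcup_{x\in B}A_{j',x}.
\]
This event is determined by the noise in $[0,jh]$, and $\PP(E_j)\le Cn^{2d+1}p\le(2n)^{-4d-3}$. By Lemma~\ref{l.trunc}, there is a coset of $\ell_0\ZZ^d$ whose intersection $B_j$ with $B$ satisfies
\[
\sum_{x\in B_j}\EE\big[\tK_{jh}(0,x)^m;E_j^c\big]\ge c .
\]
For $j\in\mathcal J$ and $x\in B_j$ define
\begin{gather*}
A^*_{j,x}=A_{j,x}\setminus\bigcup_{y\in B_j\setminus\{x\}}A_{j,y},\qquad F_{j,x}=E_j^c\cap A^*_{j,x},\\
V_{j,x}=c_0^{k+1}\,\1_{F_{j,x}}\,\tK_{jh}(0,x)\prod_{i=1}^k\tK_{D_{j,i}}(x,x).
\end{gather*}
The events $F_{j,x}$ are pairwise disjoint. The event $A^*_{j,x}$ is independent of the noise before time $jh$, and by \eqref{boost} its probability is at least $p-Cn^{2d}p^{3/2}\ge p/2$. Using \eqref{boost} with exponent $m'$, we obtain
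\begin{equation}\label{gain}
\sum_{j,x}\EE V_{j,x}^m\ge c\,|\mathcal J|\,p^{1-m/m'}\ge\frac{c\sqrt n}{\log n}\ge2
\end{equation}
for large $k$. Fix such a $k$.

\smallskip\noindent\textbf{Step 2: Concatenation.}
Consider sequences $\sigma=((j_1,x_1),\dots,(j_q,x_q))$ of pairs as above. Put
\[
T_l=\sum_{i\le l}(j_i+1)h,\qquad y_l=\sum_{i\le l}x_i .
\]
Let $F_\sigma$ be the intersection over $l$ of the events $F_{j_l,x_l}$ translated by $(T_{l-1},y_{l-1})$. Distinct sequences give disjoint events, as one sees at the first index where they differ.

The translates of the variables $V_{j_l,x_l}$ involve $q(k+1)$ intervals, separated by gaps of length $1$ and spanning $[0,T_q-1]$. The event $F_\sigma$ is determined by the noise in these intervals. Lemma~\ref{l.glue}(a) and independence give
\[
\EE\big[\tK_{T_q-1}(0,y_q)^m;F_\sigma\big]\ge\prod_{l=1}^q\EE V_{j_l,x_l}^m .
\]
The pair $(T_q,y_q)$ takes $O(q^{d+1})$ values, and $qn\le T_q\le3qn$. Summing over $\sigma$ and using \eqref{gain}, we find one value $(T,y)$ with
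$\EE\tK_{T-1}(0,y)^m\ge c\,2^qq^{-d-1}$, where $c$ does not depend on $q$.

By (P1), $\tK_{T-1}(y,0)$ has the law of $\tK_{T-1}(0,y)$. A last use of Lemma~\ref{l.glue}(a) gives $\EE\tK_{2T-1}(0,0)^m\ge c\,4^qq^{-2d-2}$. Letting $q\to\infty$ shows that $m$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.moments}]
Iterating Lemma~\ref{l.improve} gives arbitrarily small admissible exponents. By Jensen's inequality, every $m\in(0,1]$ is then admissible. Concavity of $z\mapsto z^m$ gives $\EE Z_{t+s}^m\ge\EE Z_t^m\,\EE Z_s^m$, so the limit in the proposition exists. Switching off $[0,1]$, as in the proof of Lemma~\ref{l.glue}(a), gives $\EE Z_{r+1}^m\ge c\,\EE K_r(0,0)^m$. Hence the limit exceeds $m\lambda$.
\end{proof}

\section{The number of heavy cubes}\label{s.cubes}

We prove Proposition~\ref{p.cubes} by inserting a block of fresh noise at time $s$. Lemma~\ref{l.increment} bounds the mean gain from such an insertion. Lemma~\ref{l.spread} shows that the gain is large if the polymer is spread out at time $s$.

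\begin{lemma}\label{l.increment}
If $n\ge3$ and $t\ge3n$, then $f(t+n)-f(t)\le\lambda n+C\sqrt n\log n$.
\end{lemma}

\begin{proof}
Put $T=t+n$, $k=\lfloor T/2n\rfloor\ge2$ and $h=T/k\in[2n,3n]$. Let $I_i=[(i-1)h,ih]$. In this proof $\langle\cdot\rangle$ refers to $\mu_T$, and $z_i=b_{ih}$.

Let $U'$ be an independent copy of $U_{[0,h-n]}$. Replacing $U_{I_i}$ by $U'$ in $Z_T$ produces
\[
Z^{(i)}=Z_T\Big\langle\frac{U'(z_{i-1},z_i)}{U_{I_i}(z_{i-1},z_i)}\Big\rangle,
\]
which has the law of $Z_t$. Let $p$ be the density \eqref{fdd} of $(z_1,\dots,z_k)$. By Jensen's inequality,
\[
\sum_{i=1}^k\log Z^{(i)}\ge(k-1)\log Z_T+\Big\langle\sum_{i=1}^k\log U'(z_{i-1},z_i)\Big\rangle-\langle\log p(z_1,\dots,z_k)\rangle .
\]
Lemma~\ref{l.density} gives $\EE\langle\log p\rangle\le Ck$. Since $U'$ is independent of $\mu_T$, Lemma~\ref{l.shear}(b) shows that the middle term has mean at least $kf_0(h-n)-Ck\sqrt n$. Therefore
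\[
f(T)-f(t)\le f(T)/k-f_0(h-n)+C\sqrt n .
\]
Now use $f(T)/k\le\lambda h$ and Lemma~\ref{l.rate}.
\end{proof}

\begin{lemma}\label{l.spread}
Let $(r,a,p_0)$ be given by Lemma~\ref{l.boost} for $m$ and $L$. There is $C'$, independent of $k$, such that every probability vector $\nu$ on $\ZZ^d$ with $\max_x\nu_x\le p_0^k$ satisfies
\[
\EE\log\sum_x\nu_x\prod_{i=1}^k\tK_{D_i}(x,x)\ge k(\log L-2)+\Big(\frac1m-1\Big)\log p_0^{-k}-C' .
\]
\end{lemma}

\begin{proof}
Let $\Phi$ be the logarithm on the left. Its argument is a partition function. By Lemma~\ref{l.basic}(b), we can fix $\theta>0$, depending on $r$, such that $\EE e^{\theta(\Phi-\EE\Phi)}\le e^{\theta k}$. By (P3), choose $\ell_0\ge1$ with $\PP(a\cap\tau_xa)\le e^\theta p_0^2$ for $|x|\ge\ell_0$.

Let $V=\sum_x\nu_x\1_{A_x}$. By \eqref{boost} and the bound on $\nu$,
\[
\EE V=p_0^k,\qquad\EE V^2\le(C\ell_0^d+e^{\theta k})p_0^{2k}.
\]
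The Paley--Zygmund inequality gives $\PP(V\ge p_0^k/2)\ge c'e^{-\theta k}$, with $c'>0$ independent of $k$. On this event
\[
\Phi\ge y:=k\log L+(1/m-1)\log p_0^{-k}-\log2 .
\]
By Markov's inequality, $c'e^{-\theta k}\le e^{\theta k-\theta(y-\EE\Phi)}$. This is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.cubes}]
Fix $A>0$ and $1\le s\le t$. All bounds below are uniform in $s$. Put
\[
\phi(x)=u(s-\tfrac12,x),\qquad\psi(y)=\int U_{[s,t]}(y,z)\,dz,
\]
with $\psi=1$ if $s=t$. Switching off $[s-\frac12,s]$ in $Z_t$ gives $Z^\circ=\int(G_{1/2}*\phi)\psi$. Define the random probability vector
\[
\nu_x=\frac1{Z^\circ}\int_{Q_x}(G_{1/2}*\phi)(y)\,\psi(y)\,dy .
\]
We first bound the probability of the event $\mathcal B=\{\cT_N(\nu)>N^{-A-1}\}$.

Apply Lemma~\ref{l.boost} with $m=1/(A+2)$ and a constant $L$ chosen below. Let $k$ be the largest integer with $p_0^{-k}\le N$, and put $n=h_k$. Let $U'$ be the propagator on $[0,n]$ of an independent noise, with expectation $\EE'$. Set
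\[
Z^+=\iint\phi(x)U'(x,y)\psi(y)\,dx\,dy,\qquad\Psi=\EE'\log(Z^+/Z^\circ)-\lambda n .
\]
The variable $Z^+$ has the law of $Z_{t+n-1/2}$, and $\EE\log Z^\circ\ge f(t)$. By Lemma~\ref{l.increment}, for large $N$ and $t\ge3n$,
\begin{equation}\label{mean}
\EE\Psi\le C\sqrt n\log n .
\end{equation}
Since $G_n\ge(2n)^{-d/2}G_{1/2}$, inequality \eqref{jensen} and Lemma~\ref{l.rate} give
\begin{equation}\label{always}
\Psi\ge-C\sqrt n\log n\qquad\text{almost surely}.
\end{equation}

For a better bound on $\mathcal B$, note that $G_{1/2}(y)\le CG_1(y')$ whenever $|y-y'|\le\sqrt d$. Hence
\[
\inf_{Q_x}(G_1*\phi)\cdot\inf_{Q_x}(G_1*\psi)\ge cZ^\circ\nu_x .
\]
Switch off the $k+1$ gaps of the inserted block. By Lemma~\ref{l.basic}(a),
\[
\Psi\ge\EE'\log\sum_x\nu_x\prod_{i=1}^k\tK'_{D_i}(x,x)-C_1(k+1),
\]
where $\tK'$ is built from the inserted noise and $C_1$ depends only on $d$ and $\hg$. We choose $\log L=C_1+4$.

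Truncate the entries of $\nu$ at the value of the $N$th largest one, and normalize. The resulting probability vector $\nu'$ has $\max\nu'\le1/N\le p_0^k$. On $\mathcal B$ it also satisfies $\nu\ge N^{-A-1}\nu'$. Since $N\le p_0^{-k-1}$ and $1/m-1=A+1$, Lemma~\ref{l.spread} gives $\Psi\ge2k-C''$ on $\mathcal B$, with $C''$ independent of $N$. Thus $\Psi\ge k$ on $\mathcal B$ for large $N$. Together with \eqref{mean} and \eqref{always}, this gives
\[
\PP(\mathcal B)\le Ck^{-1}\sqrt n\log n\qquad\text{for }t\ge3n .
\]
The right side tends to zero as $N\to\infty$.

It remains to switch the noise back on. Let $S$ be the union of the $N$ cubes that are heaviest for $\nu$. Given the noise outside $[s-\frac12,s]$, the variable $Z_t\,\mu_t(b_s\notin S)$ has mean $Z^\circ\cT_N(\nu)$. It exceeds $\sqrt N$ times this mean with probability at most $N^{-1/2}$. Lemma~\ref{l.basic}(a) gives $\EE|\log(Z_t/Z^\circ)|\le C$, so $\PP(Z_t<Z^\circ/\sqrt N)\le C/\log N$. Outside these two events and $\mathcal B$, we have $\mu_t(b_s\notin S)\le N^{-A}$.
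\end{proof}

\section{Necessary and sufficient conditions}\label{s.proof}

\subsection{An integration by parts estimate}

Put $\Gamma=\gamma_1/\gamma_1(0)$, where $\gamma_1$ is the covariance of the frequencies $|\xi|\le1$. Then $|\Gamma|\le1$, and $\Gamma(x)\to0$ as $|x|\to\infty$. Choose a separable real Hilbert space $\mathcal H$ and a continuous map $e:\RR^d\to\mathcal H$ with $(e(x),e(y))=\Gamma(x-y)$.

For an interval $J\subset[1,t]$, a path $b$ defines the unit vector
\[
X=X_J(b)=(e(b_s))_{s\in J}\in L^2(J,ds/|J|;\mathcal H).
\]
Thus $(X_J(b),X_J(b'))=|J|^{-1}\int_J\Gamma(b_s-b'_s)ds$. Let $z\in\RR^{2d}$ be the pair of positions of $b$ at the two ends of $J$. Under $\mu_t$, let $X^z$ and $\mathsf C^z$ be the conditional mean and the conditional covariance operator of $X$ given $z$. Define
\[
\Delta_t(J)=\EE\big\langle\|X^z-\langle X\rangle\|^2\big\rangle,\qquad
\kappa_t(J)=\EE\big\langle\|\mathsf C^z\|_{\rm op}\big\rangle .
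\]
The quantity $\Delta_t(J)$ measures how much the two endpoints reveal about the path inside $J$. Several distant islands would keep it bounded away from zero.

\begin{lemma}\label{l.ibp}
Let $N\ge2$, $A>0$, $v\ge1$ and $|J|\ge\max(2,v/\gamma_1(0))$. Then
\[
\Delta_t(J)\le C\sqrt{\frac{\log N}v}+Ce^{5v}\big(N^{-A/4}+\kappa_t(J)^{1/4}\big)+4\pi_t(N,A).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: The perturbation.}
The unnormalized polymer measure is $\mathcal E^1_{[0,t]}$ times the independent random measure built from the frequencies $|\xi|>1$. The process $H^1_J$ has covariance $|J|\gamma_1(0)(X(b),X(b'))$. We may therefore write it as $\sqrt v\,\zeta(X)$ plus an independent Gaussian process, where $\zeta$ is an isonormal Gaussian process on $L^2(J,ds/|J|;\mathcal H)$. This gives
\[
\mu_t=\mu^\zeta:=D\,\mu^\circ,\qquad D=\frac{e^{\sqrt v\,\zeta(X)}}{\mu^\circ(e^{\sqrt v\,\zeta(X)})},
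\]
where $\mu^\circ$ is a random probability measure independent of $\zeta$. Let $\zeta'$ be a further independent copy of $\zeta$. Then $\mu^{\zeta'}$ also has the law of $\mu_t$. Subscripts will show which of the two measures is used.

Jensen's inequality gives $D\le\exp(\sqrt v\,\zeta(X-\mu^\circ X))$, so $\EE\mu^\circ(D^2)\le e^{8v}$. Directly from the definition, $\EE\mu^\circ(D^{-1})\le e^{2v}$. By the Cauchy--Schwarz inequality, every random function $F\ge0$ of the path satisfies
\begin{equation}\label{compare}
\EE\mu^\zeta(F)\le e^{4v}\big(\EE\mu^\circ(F^2)\big)^{1/2},\qquad
\EE\mu^\circ(F)\le e^{v}\big(\EE\mu^\zeta(F^2)\big)^{1/2}.
\end{equation}
The same holds with $\zeta'$ in place of $\zeta$.

At each end of $J$, take the union of the $N$ cubes that are heaviest under $\mu^{\zeta'}$. Let $S\subset\RR^{2d}$ be the product of these two sets. It has volume $N^2$. Put $V(z)=\1_S(z)X^z_{\zeta'}$. Both $S$ and $V$ are independent of $\zeta$, and $\|V\|\le1$. Gaussian integration by parts in $\zeta$ gives
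\[
\EE\big\langle\zeta(V(z))\big\rangle=\sqrt v\ \EE\big\langle(X-\langle X\rangle,V(z))\big\rangle
=\sqrt v\ \EE\big\langle(X^z_\zeta-\langle X\rangle,V(z))\big\rangle .
\]
On the other hand, $\Delta_t(J)=\EE\langle(X^z_\zeta-\langle X\rangle,X_\zeta^z)\rangle$. Hence
\begin{equation}\label{three}
\Delta_t(J)\le v^{-1/2}\,\EE\big\langle\zeta(V(z))\big\rangle+2\,\EE\mu^\zeta(z\notin S)+2\,\EE\big\langle\|X^z_\zeta-X^z_{\zeta'}\|\big\rangle .
\end{equation}

\smallskip\noindent\textbf{Step 2: The first term.}
Let $p(z)$ be the density of $z$ under $\mu^\zeta$, and let $Y(z)=\zeta(V(z))$. Given $\mu^\circ$ and $\zeta'$, each $Y(z)$ is a centered Gaussian variable with variance at most $1$. Young's inequality $py\le p\log(1+p)+e^y$, with $y=Y^2/4-2\log N$, gives
\[
\frac14\,\EE\int_SpY^2\le2\log N+\EE\int p\log(1+p)+N^{-2}\,\EE\int_Se^{Y^2/4}\le2\log N+C .
\]
Here we used Lemma~\ref{l.density}. Since $Y$ vanishes outside $S$, we get $\EE\langle Y\rangle\le C\sqrt{\log N}$.

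\smallskip\noindent\textbf{Step 3: The other terms.}
The event $\Omega'=\{\mu^{\zeta'}(z\notin S)\le2N^{-A}\}$ has probability at least $1-2\pi_t(N,A)$. Apply both parts of \eqref{compare} to $F=\1_{\Omega'}\1_{\{z\notin S\}}$, the second with $\zeta'$. This yields
\[
\EE\mu^\zeta(z\notin S)\le2\pi_t(N,A)+e^{5v}(2N^{-A})^{1/4}.
\]

For fixed $\mu^\circ$ and $z$, the derivative of $X^z_\zeta$ with respect to $\zeta$ is $\sqrt v\,\mathsf C^z_\zeta$. The operator $\mathsf C_\zeta^z$ is nonnegative with trace at most $1$. Its squared Hilbert--Schmidt norm is therefore at most its operator norm. By the Gaussian Poincar\'e inequality and \eqref{compare},
\[
\EE\mu^\circ\big(\|X^z_\zeta-X^z_{\zeta'}\|^2\big)\le2v\,\EE\mu^\circ\big(\|\mathsf C^z_\zeta\|_{\rm op}\big)\le2ve^v\kappa_t(J)^{1/2}.
\]
By \eqref{compare} again, the last term of \eqref{three} is at most $Ce^{5v}\kappa_t(J)^{1/4}$.
\end{proof}

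We remove the term $\kappa_t(J)$ by passing to subintervals of a suitable length.

\begin{proposition}\label{p.pure}
If $\lambda<0$, then
\[
\lim_{T\to\infty}\ \limsup_{t\to\infty}\ \sup_{J\subset[1,t],\,|J|=T}\Delta_t(J)=0 .
\]
\end{proposition}

\begin{proof}
Let $\ep\in(0,\frac12)$. Put $A=24\ep^{-2}$ and $v=\ep^{-2}\log N$, so that $e^{5v}N^{-A/4}=e^{-v}$. By Proposition~\ref{p.cubes}, fix $N\ge2$ such that $e^{-v}\le\ep$ and $\pi_t(N,A)\le\ep$ for all large $t$. Then fix an integer $M\ge2$ with $e^{5v}(2/M)^{1/4}\le\ep$. Let $|J|\ge M^M\max(2,v/\gamma_1(0))$.

For $0\le j\le M$, let $\mathcal P_j$ be the partition of $J$ into $M^j$ equal intervals. Let $\mathcal A_j$ be generated by the positions of the path at their endpoints. The numbers
\[
q_j=\EE\big\langle\|\langle X_J\,|\,\mathcal A_j\rangle\|^2\big\rangle
\]
are nondecreasing and lie in $[0,1]$. Choose $j<M$ with $q_{j+1}-q_j\le1/M$.

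By the Markov property, the restriction of $\langle X_J|\mathcal A_j\rangle$ to $I\in\mathcal P_j$ is the conditional mean of $X_I$ given the positions at the ends of $I$. Consequently
\begin{equation}\label{mono}
M^{-j}\sum_{I\in\mathcal P_j}\Delta_t(I)=q_j-\EE\|\langle X_J\rangle\|^2\ge q_0-\EE\|\langle X_J\rangle\|^2=\Delta_t(J).
\end{equation}
For $I\in\mathcal P_j$, the law of total covariance under $\mu_t$ reads
\[
\operatorname{Cov}(X_I|\mathcal A_j)=\operatorname{Cov}\big(\langle X_I|\mathcal A_{j+1}\rangle\,\big|\,\mathcal A_j\big)+\big\langle\operatorname{Cov}(X_I|\mathcal A_{j+1})\,\big|\,\mathcal A_j\big\rangle .
\]
The expected trace of the first term, averaged over $I$, is $q_{j+1}-q_j$. Given $\mathcal A_{j+1}$, the $M$ pieces of the path inside $I$ are independent. So the second term is block diagonal, with $M$ blocks of trace at most $1/M$ each. Therefore
\[
M^{-j}\sum_{I\in\mathcal P_j}\kappa_t(I)\le2/M .
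\]
Apply Lemma~\ref{l.ibp} to each $I\in\mathcal P_j$ and average. By \eqref{mono} and concavity of the fourth root, $\Delta_t(J)\le C\ep$ for all large $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}: Sufficiency}

Assume $\lambda<0$. If $Y$ and $Y'$ are independent copies of a real random variable with median $y$, then $P(|Y-y|>\ell)\le2P(|Y-Y'|>\ell)$. Applying this to each coordinate, we see that it suffices to prove
\begin{equation}\label{replica}
\lim_{\ell\to\infty}\ \sup_{0\le s\le t}\ \EE\big\langle\1_{\{|b_s-b_s'|>\ell\}}\big\rangle=0 .
\end{equation}

Fix $\ep>0$. By Proposition~\ref{p.cubes}, there is $N$ with the following property. For all large $t$ and all $s'\in[1,t]$, the union $S_{s'}$ of the $N$ heaviest cubes at time $s'$ satisfies $\EE\mu_t(b_{s'}\notin S_{s'})\le\ep$.

Let $J\subset[1,t]$ be any interval. By Markov's inequality,
\[
\frac1{|J|}\int_J\mu_t(b_{s'}\notin S_{s'}\,|\,z)\,ds'\le\frac14
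\]
outside a set of probability $4\ep$ under $\EE\langle\cdot\rangle$. When this inequality holds, the conditional law of $b_{s'}$ gives mass at least $1/(2N)$ to some cube, for at least half of the times $s'\in J$. By Lemma~\ref{l.fourier}, there is $q>0$, depending on $N$ but not on $J$ or $t$, such that
\begin{equation}\label{norm}
\EE\big\langle\1_{\{\|X^z\|^2<q\}}\big\rangle\le4\ep .
\end{equation}

By Proposition~\ref{p.pure}, choose $T$ and then $t_0\ge2T+1$ such that \eqref{norm} and $\Delta_t(J)\le\ep q$ hold whenever $t\ge t_0$ and $|J|=T$. Let $t\ge t_0$ and $s\in[1,t]$. Then $s$ is an endpoint of some interval $J\subset[1,t]$ of length $T$. The event $F=\{|b_s-b'_s|>\ell\}$ is determined by the endpoint pairs $z$ and $z'$ of the two paths. By symmetry in the two paths,
\begin{align*}
\EE\big\langle\1_F\|X^z\|^2\big\rangle
&=\tfrac12\,\EE\big\langle\1_F\|X^z-X^{z'}\|^2\big\rangle+\EE\big\langle\1_F\,(X^z,X^{z'})\big\rangle\\
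&\le\Delta_t(J)+\frac1T\int_J\EE\big\langle\1_F\,\Gamma(b_{s'}-b'_{s'})\big\rangle\,ds'\\
&\le\ep q+\sup_{|x|\ge\ell/2}|\Gamma(x)|+\frac{8dT}{\ell^2}.
\end{align*}
The last step uses Lemma~\ref{l.shear}(a) and Chebyshev's inequality. By \eqref{norm}, the left side is at least $q(\EE\langle\1_F\rangle-4\ep)$. Hence $\EE\langle\1_F\rangle\le6\ep$ for large $\ell$, uniformly in $t\ge t_0$ and $s\in[1,t]$.

In the remaining cases $s\le t_0$, and Lemma~\ref{l.shear}(a) gives $\EE\langle\1_F\rangle\le2dt_0/\ell^2$. This proves \eqref{replica}. \qed

\subsection{Proof of Theorem~\ref{t.main}: Necessity}

We follow the overlap argument of \cite{CaH,CSY,RT}. Let $Z^R_t$ and $\rho^R_t$ correspond to the noise $W^R$. Jensen's inequality gives $f(T)\le\EE\log Z^R_T$. By It\^o's formula, and since $\gamma_R-\gamma_1$ is nonnegative definite,
\begin{align*}
-2f(T)\ge-2\,\EE\log Z^R_T&=\int_0^T\EE\iint\gamma_R(x-y)\rho^R_t(x)\rho^R_t(y)\,dx\,dy\,dt\\
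&\ge\int_0^T\EE\iint\gamma_1(x-y)\rho^R_t(x)\rho^R_t(y)\,dx\,dy\,dt .
\end{align*}
As $R\to\infty$, $\rho^R_t\to\rho_t$ in $L^1(\RR^d)$ in probability. So the inequality holds with $\rho_t$ in place of $\rho_t^R$. If $\lambda=0$, its left side is $o(T)$. By Lemma~\ref{l.fourier}, for all $\eta,\ell>0$,
\[
\frac1T\int_0^T\PP\Big(\sup_y\int_{|x-y|\le\ell}\rho_t(x)\,dx>\eta\Big)dt\longrightarrow0 .
\]
This proves part (ii). \qed

\subsection{Proof of Corollary~\ref{c.frac}}

For these noises $\hg$ is homogeneous of degree $\alpha-d$ with $0<\alpha<2$. In the fractional case $\alpha=2\sum_j(1-H_j)$. Assumptions (A1) and (A2) hold for every multiple $\beta\dot W$. The change of variables $(t,x)\mapsto(a^2t,ax)$ shows that $Z_{a^2t}$ has the law of the total mass at time $t$ for the noise $a^{1-\alpha/2}\dot W$. The exponent of $\beta\dot W$ is therefore $\beta^{4/(2-\alpha)}\lambda$. By Lemma~\ref{l.large} it is negative for large $\beta$. So $\lambda<0$, and Theorem~\ref{t.main}(i) applies. \qed

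\appendix
\section{Some lemmas}

\begin{lemma}\label{l.unit}
There are $C_0\ge1$ and $\theta_1>0$ such that the following holds for all $R$. If $|I|\le1$, $\nu$ is a probability measure and $Y=\int w_I^R\,d\nu$, then $\EE Y^2\le C_0$ and $\EE Y^{-\theta_1}\le C$. For every interval $I$, $\EE w^R_I(x,y)^2\le C_0^{\lceil|I|\rceil}$. The same bounds hold for $w_I$.
\end{lemma}

\begin{proof}
Let $t=|I|\le1$. Let $b,b'$ be independent Brownian bridges from $0$ to $0$, and let $B,B'$ be independent Brownian motions. On $[0,t/2]$, the law of a bridge has density at most $2^{d/2}$ with respect to Wiener measure. By (P2), the Cauchy--Schwarz inequality and time reversal,
\[
\EE w_I^R(x,y)^2=E\,e^{\int_0^t\gamma_R(b_s-b'_s)ds}\le E\,e^{2\int_0^{t/2}\gamma_R(b_s-b_s')ds}\le2^dE\,e^{2\int_0^{t/2}\gamma_R(B_s-B'_s)ds}.
\]
The last expectation is the second moment at time $t/2$ of the solution with noise $\sqrt2\,\dot W^R$ and initial value $1$. In Fourier variables, each term of its chaos expansion is the integral of a nonnegative function and increases with $R$ and $t$. So (A2) bounds it uniformly. Jensen's inequality gives $\EE Y^2\le C_0$. The bound for longer intervals follows by subdivision and independence.

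For the negative moment, let $M_s$ be the conditional expectation of $Y$ given the noise up to time $s$. It is a positive continuous martingale that starts from $1$. Given this noise, $Y/M_s$ has the same form as $Y$. Hence $\EE[Y^2|\mathcal F_s]\le C_0M_s^2$, and by continuity this also holds at stopping times.

Let $\sigma_j$ be the first time at which $M=2^{-j}$, with $\sigma_j=\infty$ if there is none. On $\{\sigma_j<\infty\}$, optional stopping gives
\[
\EE\big[Y\1_{\{\sigma_{j+1}=\infty\}}\big|\mathcal F_{\sigma_j}\big]\ge2^{-j-1}.
\]
By the Cauchy--Schwarz inequality, $\PP(\sigma_{j+1}=\infty|\mathcal F_{\sigma_j})\ge1/(4C_0)$ there. Thus $\PP(Y\le2^{-j})\le(1-1/(4C_0))^j$, which gives the negative moment. Fatou's lemma transfers all the bounds to $w_I$.
\end{proof}

\begin{lemma}\label{l.density}
Let $1\le s_1<\dots<s_k\le t$ with $s_{i+1}-s_i\ge2$. Let $p$ be the density of $(b_{s_1},\dots,b_{s_k})$ under $\mu_t$. Then $\EE\int p\log(1+p)\le Ck$.
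\end{lemma}

\begin{proof}
Switch off the intervals $[s_i-1,s_i]$ and $[s_i,\min(s_i+1,t)]$. Let $\cG$ be generated by the noise outside them, and let $p^\circ$ be the density for the resulting polymer. Given the path outside these intervals, the $b_{s_i}$ are independent Gaussian vectors with variance at least $1/2$ per coordinate. Hence $p^\circ\le1$.

We have $p=p^\circ D/\bar D$, where $D(z)$ is an average of products of at most $2k$ independent factors $w$, and $\bar D=\int p^\circ D$. By Lemmas~\ref{l.unit} and \ref{l.basic}(a),
\[
\EE[D(z)^2|\cG]\le C_0^{2k},\qquad\EE\log\bar D\ge-Ck .
\]
Since $\int p^\circ D^2\ge\bar D^2$, Jensen's inequality gives
\[
\int p\log(1+p)\le\log\Big(1+\int p^2\Big)\le\log2+\log\int p^\circ D^2-2\log\bar D .
\]
Take expectations.
\end{proof}

\begin{lemma}\label{l.fourier}
For all $\eta,\ell>0$ there is $q>0$ with the following property. If a probability measure $\rho$ gives mass at least $\eta$ to some ball of radius $\ell$, then $\iint\gamma_1(x-y)\rho(dx)\rho(dy)\ge q$.
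\end{lemma}

\begin{proof}
By (A1), $\hg>0$ almost everywhere on a ball $B\subset\{|\xi|\le1\}$ centered at $0$. Choose a bounded function $\chi\ge0$, supported in $B$, whose Fourier transform is nonnegative and at least $1$ on $\{|x|\le2\ell\}$. Then $\int|\widehat\rho|^2\chi\ge\eta^2$. Choose $\delta>0$ with $\int_{\{\hg<\delta\}}\chi\le\eta^2/2$. Since $|\widehat\rho|\le1$, we get
$\int_B|\widehat\rho|^2\,\hg\ge\delta\eta^2/(2\|\chi\|_\infty)$.
\end{proof}

\begin{lemma}\label{l.large}
Suppose that {\rm(A1)} and {\rm(A2)} hold for $\beta\dot W$ for every $\beta>0$. Then the exponent $\lambda$ of $\beta\dot W$ is negative for large $\beta$.
\end{lemma}

\begin{proof}
Use \eqref{CVbound} with $n=1$ and $m=1/2$. Each term $\EE K_1(0,y)^{1/2}$ is at most $(\EE K_1(0,y))^{1/2}$, which is summable and does not depend on $\beta$. So it suffices to show that each term tends to zero as $\beta\to\infty$. By Jensen's inequality we may replace $W$ by $W^1$. By uniform integrability it is then enough to prove convergence to zero in probability.

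Write $H=H^1_{[0,1]}$ and $\sigma^2=\gamma_1(0)$. The variable in question is the total mass of
\[
\mathcal Z(db)=e^{\beta H(b)-\beta^2\sigma^2/2}P(db),
\]
where $P$ is a fixed finite measure on paths. Partition path space into countably many Borel sets $B_i$, with paths $b^i$ such that $\EE[H(b)H(b^i)]\ge\sigma^2/2$ for $b\in B_i$. A Gaussian change of measure gives
\[
\EE\big[\mathcal Z(B_i);H(b^i)\le\sqrt\beta\big]\le P(B_i)\,\PP\big(H(b^i)\le\sqrt\beta-\beta\sigma^2/2\big)\longrightarrow0 .
\]
So each $\mathcal Z(B_i)$ tends to zero in probability. Since $\EE\mathcal Z(B_i)=P(B_i)$ is summable, the same is true of the total mass.
\end{proof}

\end{document}
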